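\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,cite,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Balg}{The Book Algorithm}

\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\Ex{\mathbb{E}}
\newcommand\cS{\mathcal{S}}
\newcommand\eps{\varepsilon}
\newcommand\id{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Upper bounds for Ramsey numbers with very many colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R_r(k)$ be the $r$-colour Ramsey number of $K_k$. The method of Erd\H{o}s and Szekeres bounds $R_r(k)$ by a constant multiple of the multinomial coefficient $M_r(k) = (r(k-2))!/((k-2)!)^r$. We prove that there is an absolute constant $c > 0$ such that
$$R_r(k) \le \exp\bigg( - \frac{ck}{\log k \, \log (rk)} \bigg) M_r(k)$$
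whenever $2 \le r \le \exp\big( ck/(\log k)^2 \big)$. Earlier improvements by an unbounded factor required $r \le \sqrt{k}$. The proof uses a book algorithm that has no density-boost steps, and in which the spines may have as few as two vertices.
\end{abstract}

\maketitle

\section{Introduction}

The Ramsey number $R_r(k)$ is the least $n$ for which each colouring of $E(K_n)$ with $r$ colours has a monochromatic $K_k$. The benchmark for upper bounds is the neighbourhood-chasing argument of Erd\H{o}s and Szekeres~\cite{ESz35}, which for triangles goes back to Schur~\cite{Schur}. Carried out with care (see~\cite{GG,Involve}), it gives
\begin{equation}\label{eq:ESz}
R_r(k) = O\big( M_r(k) \big), \qquad \text{where} \qquad M_r(k) = \binom{r(k-2)}{k-2,\ldots,k-2} = r^{rk} e^{-\Theta( r \log (rk) )}.
\end{equation}
In the other direction, Erd\H{o}s~\cite{E47} and Abbott~\cite{A72} showed that $R_r(k) \ge 2^{\Omega(rk)}$; see~\cite{CP} for more recent work on the constant. For small cliques and many colours this is not the truth, since a construction of OpenAI~\cite{OAI} shows that $R_r(3)$ grows faster than any exponential function of $r$.

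When the number of colours is small, \eqref{eq:ESz} is now known to be far from tight. Campos, Griffiths, Morris and Sahasrabudhe~\cite{CGMS} improved it by an exponential factor for $r = 2$, and their method was optimised by Gupta, Ndiaye, Norin and Wei~\cite{GNNW}. Balister, Bollob\'as, Campos, Griffiths, Hurley, Morris, Sahasrabudhe and Tiba~\cite{BBCGHMST} then did the same for every fixed $r$, proving that $R_r(k) \le \exp(-ck/r^{12})\, r^{rk}$ for $k \ge Cr^{20}$. The dependence on $r$ was improved by Narang and Tang~\cite{NT}, by Yang and Mao~\cite{YM}, and most recently by Jo~\cite{Jo}, who showed that
\begin{equation}\label{eq:Jo}
R_r(k) \le \exp\bigg( - \frac{ck}{r \log^2 (2r)} \bigg) r^{rk} \qquad \text{whenever} \qquad k \ge C r^2 \log^6 (2r).
\end{equation}

All of these results need $r \le \sqrt{k}$, and there is a structural reason for this. The proofs find a monochromatic book whose spine has $t \le k/r$ vertices, which gains a factor of about $e^{t^2/k}$, while a single `density-boost' step of the algorithm costs a factor of $r$. When $r > \sqrt{k}$ not even one such step is affordable, and when $r > k$ there is no room for a spine at all. In this range, as far as we know, only the constant factor in~\eqref{eq:ESz} has been improved (see~\cite{Involve,Eliahou}).

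The aim of this paper is to beat~\eqref{eq:ESz} when the number of colours is as large as $\exp\big(k^{1-o(1)}\big)$.

\begin{theorem}\label{thm:main}
There exists a constant $c > 0$ such that
$$R_r(k) \le \exp\bigg( - \frac{ck}{\log k \, \log (rk)} \bigg) M_r(k)$$
for all integers $k \ge 3$ and\/ $2 \le r \le \exp\big( ck/(\log k)^2 \big)$.
\end{theorem}

For example, if $r$ is polynomial in $k$ then the saving is $\exp\big( \Omega( k/(\log k)^2 ) \big)$. The theorem also improves on~\eqref{eq:Jo} as soon as $r \ge (\log k)^2$ and $k$ is large, and it comes from a bound (Theorem~\ref{thm:offdiag}) that holds for arbitrary off-diagonal Ramsey numbers.

Let us be clear about where this falls short of what one would like. Theorem~\ref{thm:main} says nothing when $k$ is fixed, and in particular nothing about triangles. The saving is not quite exponential in $k$, so for fixed $r$ it is weaker than that of~\cite{BBCGHMST}. Finally, it is negligible compared with $r^{rk}$, and so leaves open the main problem, of deciding how $R_r(k)^{1/k}$ grows with $r$.

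The proof is based on the multicolour book algorithm of~\cite{BBCGHMST}, with two changes. The first is that we remove the density-boost steps altogether. In their place we use a geometric lemma (Lemma~\ref{lem:geometric}) of the kind proved by Narang and Tang~\cite{NT}, which lets us take a colour step at any time, at a quasi-polynomial price per colour. The second change is what allows $r$ to exceed $k$. We give each colour its own spine length, determined by how far its density falls below the Erd\H{o}s--Szekeres threshold, and we find the last two vertices of a spine simultaneously. A colour of nearly the right density needs a spine of only two vertices, and therefore needs \emph{no} steps of the algorithm. As a result, the total number of steps can be much smaller than the number of colours. As in~\cite{GNNW} and~\cite{Jo}, the resulting books are fed into an induction over off-diagonal Ramsey numbers.

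In Section~\ref{sec:book} we state our theorem on monochromatic books, together with the key lemma and the algorithm used to prove it. The key lemma is proved in Section~\ref{sec:key}, and the book theorem in Section~\ref{sec:book:proof}. In Section~\ref{sec:final} we run the induction and deduce Theorem~\ref{thm:main}.

\section{The Book Theorem}\label{sec:book}

Given a colouring of $E(K_n)$, write $N_i(x)$ for the neighbourhood of a vertex $x$ in colour $i$, and $N_i(T)$ for the common neighbourhood in colour $i$ of a set $T$. If $T$ is a clique in colour $i$, then we call $T$ the \emph{spine} and $N_i(T)$ the \emph{page set} of a monochromatic book. Logarithms are natural. Throughout the rest of the paper we fix integers $r \ge 2$ and $k \ge 2^8$, and set
$$\alpha = \frac{1}{64k} \qquad \text{and} \qquad L = 2^8 \, r \log r \, \log k \, \log(rk).$$

To see why a spine with two vertices is of any use, consider a colouring for which the Erd\H{o}s--Szekeres argument is tight. Every colour has density about $1/r$, but inside $N_i(x)$ the density of colour $i$ must be smaller by a factor of about $1 - 1/k$, since the clique that we need in that colour has become smaller. An edge $xy$ of colour $i$ with
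$$|N_i(x) \cap N_i(y)| \ge (1 - \alpha) \, n / r^2$$
therefore beats the argument by a factor of $1 + \Omega(1/k)$. More generally, suppose that colour $i$ has density only $(1 - \Delta/k)/r$. A book with a spine of size $t$ and a page set of the `expected' size then loses a factor of $e^{O(\Delta t/k)}$ and gains a factor of $e^{\Omega(t^2/k)}$, so it suffices to take $t = 2 + O(\Delta)$.

The following theorem provides such books. The point is that the size of the reservoir $X$ depends on the amounts $d_i$ by which the spine lengths exceed two.

\begin{theorem}\label{thm:book}
Let\/ $\chi$ be an $r$-colouring of\/ $E(K_n)$, let $X \subset V(K_n)$, and for each $i \in [r]$ let $d_i \in \{0,\ldots,k\}$ and $p_i \in \{0\} \cup [1/2rk,1]$. Suppose that $|N_i(x)| \ge p_i n$ for every $x \in X$ and $i \in [r]$, and that
$$|X| \ge \exp\big( (d_1 + \cdots + d_r + 1) L \big).$$
Then, for some $i \in [r]$, there is a clique $T$ in colour $i$ of size $t = d_i + 2$ such that
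$$|N_i(T)| \ge p_i^t \cdot e^{-t(t-1)/64k} \cdot n.$$
\end{theorem}

We allow $p_i = 0$ in order to handle colours that are very sparse; for these we will simply ask for a clique that is too large to exist. Each round of our algorithm consists of one application of the following lemma.

\begin{lemma}\label{lem:key}
Let\/ $\chi$ be an $r$-colouring of\/ $E(K_n)$, let $X,Y_1,\ldots,Y_r \subset V(K_n)$ with $|X| \ge e^L$, and let $\rho_1,\ldots,\rho_r \in \{0\} \cup [1/4rk,1]$. Suppose that $|N_i(x) \cap Y_i| \ge \rho_i |Y_i|$ for every $x \in X$ and $i \in [r]$. Then there exist a vertex $x \in X$, a colour $\ell \in [r]$, and sets $X' \subset N_\ell(x) \cap X$ and $Y' \subset N_\ell(x) \cap Y_\ell$ with
\begin{equation}\label{eq:key:sizes}
|X'| \ge e^{-L} |X| \qquad \text{and} \qquad |Y'| \ge \rho_\ell |Y_\ell|,
\end{equation}
such that
\begin{equation}\label{eq:key:density}
|N_\ell(y) \cap Y'| \ge (1 - \alpha) \rho_\ell |Y'|
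\end{equation}
for every $y \in X'$.
\end{lemma}

This should be compared with~\cite[Lemma~2.2]{BBCGHMST}, in which the reservoir may shrink by a much larger factor in return for an increase in density. Here there is no such alternative: at a fixed price, we can always add a vertex to one of the spines while losing almost nothing in density.

The input to the algorithm is a colouring $\chi$, a set $X$ and parameters $d_i$ and $p_i$ as in Theorem~\ref{thm:book}.

\begin{Balg}
Start with $T_i = \emptyset$ and $Y_i = V(K_n)$ for each $i \in [r]$.
\begin{enumerate}[label=\arabic*.]
\item Choosing a vertex: apply Lemma~\ref{lem:key} to $X,Y_1,\ldots,Y_r$ with $\rho_i = (1 - \alpha)^{|T_i|} p_i$, to obtain $x$, $\ell$, $X'$ and $Y'$.\smallskip
\item Colour step: if $|T_\ell| < d_\ell$, then update
$$X \to X', \qquad Y_\ell \to Y' \qquad \text{and} \qquad T_\ell \to T_\ell \cup \{x\},$$
and return to Step~1.\smallskip
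\item Closing step: if $|T_\ell| = d_\ell$, then choose any $y \in X'$, output $T = T_\ell \cup \{x,y\}$, and stop.
\end{enumerate}
\end{Balg}

Note that if $d_\ell = 0$, then the algorithm stops the first time that colour $\ell$ is offered. When $r > k$, this will be the case for most of the colours.

\section{The Proof of the Key Lemma}\label{sec:key}

The main step is the following geometric lemma, which bounds the size of a set in which each pair of points is negatively correlated in at least one of $r$ coordinates. Bounds of this type (for Schrijver's theta function of a product of graphs) are due to Narang and Tang~\cite{NT}, and we claim no novelty for it. We give a short proof of the version that we need, using the polynomials from Newman's rational approximation of $|x|$~\cite{Newman}, in the spirit of Beigel, Reingold and Spielman~\cite{BRS}.

\begin{lemma}\label{lem:geometric}
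Let $D,\Lambda \ge 2$, let $I$ be a finite set, and let $\sigma_1,\ldots,\sigma_r \colon I \to \R^n$ be functions with $\|\sigma_i(x)\|^2 \le D$ for every $x \in I$ and $i \in [r]$. Suppose that for all distinct $x,y \in I$ there exists $i \in [r]$ such that
$$- \Lambda \le \big\langle \sigma_i(x), \sigma_i(y) \big\rangle \le -1.$$
Then $|I| \le \exp\big( 40 \, r \log r \, \log \Lambda \, \log D \big)$.
\end{lemma}

We will use the positivity of moments from~\cite[Lemma~3.2]{BBCGHMST}, in the following form.

\begin{lemma}\label{lem:moments}
Let $U$ and\/ $U'$ be independent uniformly random elements of a finite set $I$, let $\sigma_1,\ldots,\sigma_r \colon I \to \R^n$, and set $Z_i = \langle \sigma_i(U), \sigma_i(U') \rangle$. Then $\Ex\big[ F(Z_1,\ldots,Z_r) \big] \ge 0$ for every polynomial $F$ with non-negative coefficients.
\end{lemma}

\begin{proof}
The expectation of the monomial $Z_1^{a_1} \cdots Z_r^{a_r}$ is the squared norm of the vector $\Ex\big[ \sigma_1(U)^{\otimes a_1} \otimes \cdots \otimes \sigma_r(U)^{\otimes a_r} \big]$.
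\end{proof}

Next, let $m$ be the least even integer with $3^m \ge 4r$, let $J = \lceil \log_2 \Lambda \rceil$, and define
$$P(z) = \prod_{j=0}^{J-1} \big( 1 + 2^{-j} z \big)^m \qquad \text{and} \qquad E(z) = \frac{P(z) + P(-z)}{2}.$$
Since $m$ is even, $P$ and $E$ are non-negative on $\R$. Moreover, each of the polynomials $P - 1$ and $P - E$ has non-negative coefficients. The useful property of $P$ is that on $[-\Lambda,-1]$ it is much smaller than its even part.

\begin{lemma}\label{lem:newman}
If\/ $-\Lambda \le z \le -1$, then $P(z) \le E(z)/2r$.
\end{lemma}

\begin{proof}
Set $u = -z$, and note that $|1 - 2^{-j} u| \le 1 + 2^{-j} u$ for every $j$. There is some $0 \le j < J$ with $2^j \le u \le 2^{j+1}$, and for this $j$ we have the stronger bound $|1 - 2^{-j} u| \le (1 + 2^{-j} u)/3$. Hence $P(z) \le 3^{-m} P(-z) \le 2 E(z) / 4r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:geometric}]
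We may assume that $I$ is non-empty. Define $U$, $U'$ and $Z_1,\ldots,Z_r$ as in Lemma~\ref{lem:moments}, and set $W = \Ex\big[ P(Z_1) \cdots P(Z_r) \big]$. By Lemma~\ref{lem:moments}, and since $P - 1$ and $P - E$ have non-negative coefficients, we have
\begin{equation}\label{eq:W}
W \ge 1 \qquad \text{and} \qquad \Ex\Big[ E(Z_i) \prod_{j \ne i} P(Z_j) \Big] \le W
\end{equation}
for each $i \in [r]$. If $U = U'$, then $0 \le Z_i \le D$ for every $i$, and so $P(Z_1) \cdots P(Z_r) \le P(D)^r$. If $U \ne U'$, then $Z_i \in [-\Lambda,-1]$ for some $i$, and so, by Lemma~\ref{lem:newman} and since $P$ and $E$ are non-negative,
$$P(Z_1) \cdots P(Z_r) \le \frac{1}{2r} \sum_{i=1}^r E(Z_i) \prod_{j \ne i} P(Z_j).$$
Taking expectations and using~\eqref{eq:W}, we obtain $W \le P(D)^r/|I| + W/2$, and therefore
$$|I| \le 2 P(D)^r \le 2 (1 + D)^{rmJ}.$$
The lemma follows, since $m \le 6 \log r$, $J \le 3 \log \Lambda$ and $1 + D \le D^2$.
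\end{proof}

To deduce the key lemma, we apply Lemma~\ref{lem:geometric} to a set that contains no edge with a large common neighbourhood in its own colour.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Set $m_i = \lceil \rho_i |Y_i| \rceil$, and for each $x \in X$ and $i \in [r]$ choose a set $N'_i(x) \subset N_i(x) \cap Y_i$ of size exactly $m_i$. If $m_i = 0$ then let $\sigma_i$ be identically zero. Otherwise, set $\theta_i = m_i / |Y_i| \ge \rho_i \ge 1/4rk$, and define
$$\sigma_i(x) = \frac{\id_{N'_i(x)} - \theta_i \id_{Y_i}}{\theta_i \sqrt{\alpha |Y_i|}} \in \R^n,$$
so that
\begin{equation}\label{eq:inner}
\big\langle \sigma_i(x), \sigma_i(y) \big\rangle = \frac{1}{\alpha} \bigg( \frac{|N'_i(x) \cap N'_i(y)|}{\theta_i m_i} - 1 \bigg)
\end{equation}
for all $x,y \in X$. In either case, all of the inner products are at least $-1/\alpha \ge -k^2$, and $\|\sigma_i(x)\|^2 \le 4rk/\alpha \le (rk)^3$.

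Say that an edge $xy$ inside $X$ is \emph{good} if $\langle \sigma_i(x), \sigma_i(y) \rangle > -1$, where $i = \chi(xy)$. Let $I \subset X$ be a maximal set containing no good edge. By Lemma~\ref{lem:geometric}, applied with $\Lambda = k^2$ and $D = (rk)^3$, we have
$$|I| \le \exp\big( 240 \, r \log r \, \log k \, \log(rk) \big) \le \frac{e^L}{2r},$$
and in particular $|I| \le |X|/2$. By maximality, each vertex of $X \setminus I$ sends a good edge to $I$. There are therefore a vertex $x \in I$ and a colour $\ell \in [r]$ such that the set $X'$ of vertices of $X$ joined to $x$ by a good edge of colour $\ell$ satisfies
$$|X'| \ge \frac{|X|}{2r|I|} \ge e^{-L} |X|.$$
Set $Y' = N'_\ell(x)$, and note that~\eqref{eq:key:sizes} holds. If $m_\ell = 0$ then~\eqref{eq:key:density} is trivial. Otherwise, by~\eqref{eq:inner}, each $y \in X'$ satisfies
$$|N_\ell(y) \cap Y'| \ge |N'_\ell(x) \cap N'_\ell(y)| \ge (1 - \alpha) \theta_\ell m_\ell \ge (1 - \alpha) \rho_\ell |Y'|,$$
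which is~\eqref{eq:key:density}.
\end{proof}

\section{Proof of the Book Theorem}\label{sec:book:proof}

Since there is only one way in which the sets are updated, the analysis of the algorithm is brief. Let $\chi$, $X$, $d_i$ and $p_i$ be as in Theorem~\ref{thm:book}, and set $d = d_1 + \cdots + d_r$. The following lemma records the state of the algorithm at the start of each round.

\begin{lemma}\label{lem:invariants}
Whenever the algorithm reaches Step~1, the following hold for each $i \in [r]$, where $t_i = |T_i|$.
\begin{enumerate}[label=$(\alph*)$]
\item $T_i$ is a clique in colour $i$, with $t_i \le d_i$ and $X \cup Y_i \subset N_i(T_i)$.
\item $|N_i(x) \cap Y_i| \ge (1 - \alpha)^{t_i} p_i |Y_i|$ for every $x \in X$.
\item $|Y_i| \ge p_i^{t_i} (1 - \alpha)^{\binom{t_i}{2}} n$.
\item $|X| \ge \exp\big( (d + 1 - t_1 - \cdots - t_r) L \big)$.
\end{enumerate}
In particular, the conditions of Lemma~\ref{lem:key} are satisfied.
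\end{lemma}

\begin{proof}
Properties $(a)$--$(d)$ hold at the start, by the assumptions of Theorem~\ref{thm:book}. Whenever they hold we have $|X| \ge e^L$ and $(1 - \alpha)^{t_i} \ge 1 - \alpha k \ge 1/2$, so Lemma~\ref{lem:key} can be applied. Now consider a colour step in colour $\ell$. For $i \ne \ell$, properties $(a)$--$(c)$ are preserved because $T_i$ and $Y_i$ are unchanged and $X' \subset X$. For $i = \ell$, property $(a)$ is preserved because $x \in X$ and $X' \cup Y' \subset N_\ell(x)$, property $(b)$ by~\eqref{eq:key:density}, and property $(c)$ by~\eqref{eq:key:sizes}. Finally, $(d)$ is preserved by~\eqref{eq:key:sizes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:book}]
There are at most $d$ colour steps, so the algorithm reaches the closing step in some colour $\ell$. The set $X'$ is then non-empty, by~\eqref{eq:key:sizes}. By Lemma~\ref{lem:invariants}$(a)$, the output $T = T_\ell \cup \{x,y\}$ is a clique in colour $\ell$ of size $t = d_\ell + 2$, and $N_\ell(y) \cap Y' \subset N_\ell(T)$. By~\eqref{eq:key:sizes},~\eqref{eq:key:density} and Lemma~\ref{lem:invariants}$(c)$, it follows that
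$$|N_\ell(T)| \ge (1 - \alpha)^{2d_\ell + 1} p_\ell^2 \, |Y_\ell| \ge p_\ell^t (1 - \alpha)^{\binom{t}{2}} n.$$
Since $1 - \alpha \ge e^{-2\alpha}$ and $\alpha = 1/64k$, this is the claimed bound.
\end{proof}

\section{Deducing the bound on $R_r(k)$}\label{sec:final}

Let $\cS = \{0,1,\ldots,k-2\}^r$, and write $e_1,\ldots,e_r$ for the standard basis vectors. For $s \in \cS$, let $|s| = s_1 + \cdots + s_r$, and define
$$M(s) = \binom{|s|}{s_1,\ldots,s_r} \qquad \text{and} \qquad N(s) = R(s_1 + 2, \ldots, s_r + 2) - 1.$$
Thus $N(s)$ is the largest $n$ such that some $r$-colouring of $E(K_n)$ has no $K_{s_i+2}$ in colour $i$ for any $i \in [r]$. We will deduce Theorem~\ref{thm:main} from the following off-diagonal bound.

\begin{theorem}\label{thm:offdiag}
Let $r \ge 2$ and $k \ge 2^8$, and set $\eps = 2^{-11}/L$. Then
$$N(s) \le 4k \cdot r^{3\eps k/2} \cdot M(s)^{1 - \eps}$$
for every $s \in \cS$.
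\end{theorem}

We need two standard facts about multinomial coefficients, which are proved in Appendix~\ref{app}. The first is a crude form of the Erd\H{o}s--Szekeres bound.

\begin{lemma}\label{lem:ESz}
$N(s) \le 2k \cdot M(s)$ for every $s \in \cS$.
\end{lemma}

\begin{lemma}\label{lem:multinomial}
Let $s \in \cS$ be non-zero, and set $q_i = s_i/|s|$. Then
\begin{equation}\label{eq:entropy}
\sum_{i \,:\, s_i > 0} s_i \log(1/q_i) \le \log M(s) + r \log(rk).
\end{equation}
Moreover, if $q_i \le 2/3$ and $1 \le t \le s_i$, then
\begin{equation}\label{eq:ratio}
M(s - te_i) \le q_i^t \cdot e^{-t(t-1)/6s_i} \cdot M(s).
\end{equation}
\end{lemma}

In a minimal counterexample to Theorem~\ref{thm:offdiag}, each colour has degree at most a certain threshold at every vertex, and these thresholds sum to only slightly more than $n$. The total amount by which the degrees fall below the thresholds is therefore small, and this total is what we pay for in Theorem~\ref{thm:book}.

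\begin{proof}[Proof of Theorem~\ref{thm:offdiag}]
Write $f(s)$ for the claimed bound. Suppose that $s \in \cS$ is a counterexample with $K = |s|$ minimal, and set $\mu = \log M(s)$. By Lemma~\ref{lem:ESz} we have $M(s)^\eps > 2 r^{3\eps k/2}$, and therefore
\begin{equation}\label{eq:mu}
\mu > \frac{3k \log r}{2} + 2^{10} L.
\end{equation}
Since $M(s) \le r^K$, it follows that $K > 3k/2$, and hence $q_i = s_i/K \le 2/3$ for every $i \in [r]$. Let $n = N(s)$, note that $n > f(s) \ge e^{\mu/2} \ge K$, and let $\chi$ be an $r$-colouring of $E(K_n)$ with no $K_{s_i+2}$ in colour $i$ for any $i \in [r]$.

If $T$ is a clique in colour $i$ of size $1 \le t \le s_i$, then $N_i(T)$ contains no $K_{s_i - t + 2}$ in colour $i$. By the minimality of $K$ and~\eqref{eq:ratio}, and since $\eps \le 1/2$, it follows that
\begin{equation}\label{eq:page}
|N_i(T)| \le f(s - te_i) < q_i^{(1-\eps)t} \cdot e^{-t(t-1)/12s_i} \cdot n.
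\end{equation}
In particular $|N_i(x)| \le q_i^{1-\eps} n$ for every vertex $x$ and colour $i$ (if $s_i = 0$ then both sides are zero). We define the \emph{deficit} of $x$ in colour $i$ to be
$$\Delta_i(x) = K \bigg( q_i^{1-\eps} - \frac{|N_i(x)|}{n} \bigg) \ge 0.$$
Since the degrees of $x$ sum to $n - 1$, we have
\begin{equation}\label{eq:deficit}
\sum_{i=1}^r \Delta_i(x) = \frac{K}{n} + \sum_{i \,:\, s_i > 0} s_i \big( q_i^{-\eps} - 1 \big) \le 1 + 2\eps \sum_{i \,:\, s_i > 0} s_i \log(1/q_i) \le 1 + 4\eps\mu.
\end{equation}
Here the first inequality holds because $\eps \log(1/q_i) \le \eps \log(rk) \le 1$, and the second follows from~\eqref{eq:entropy}, since $r \log(rk) \le \mu$ by~\eqref{eq:mu}.

We next choose the reservoir. For each vertex $x$ and each $i \in [r]$, set
$$d_i(x) = \min\big\{ s_i, \lfloor 64 \Delta_i(x) \rfloor \big\}.$$
By~\eqref{eq:deficit}, these non-negative integers sum to at most
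$$b = 64 + 256 \eps \mu = 64 + \frac{\mu}{8L},$$
so the vector $(d_1(x),\ldots,d_r(x))$ takes at most $2^{b+r}$ different values. Let $(d_1,\ldots,d_r)$ be the most common one, and let $X$ be the set of vertices at which it occurs. By~\eqref{eq:mu} we have $2(b+1)L = \mu/4 + 130L \le \mu/2$, and therefore
$$|X| \ge 2^{-(b+r)} e^{\mu/2} \ge e^{(b+1)L} \ge \exp\big( (d_1 + \cdots + d_r + 1) L \big).$$

If $d_i = s_i$ then set $p_i = 0$. If $d_i < s_i$, then $\Delta_i(x) < (d_i + 1)/64$ for every $x \in X$. Since $1/K = q_i/s_i \le q_i^{1-\eps}/s_i$, it follows that $|N_i(x)| \ge p_i n$ for every $x \in X$, where
$$p_i = q_i^{1-\eps} \bigg( 1 - \frac{d_i + 1}{64 s_i} \bigg) \ge \frac{1}{2rk}.$$
We may therefore apply Theorem~\ref{thm:book}, to obtain a colour $i$ and a clique $T$ in that colour of size $t = d_i + 2$, with
$$|N_i(T)| \ge p_i^t \cdot e^{-t(t-1)/64k} \cdot n.$$
If $d_i = s_i$, then $T$ is a copy of $K_{s_i+2}$ in colour $i$. If $d_i = s_i - 1$, then $p_i > 0$, so $N_i(T)$ is non-empty, and $T$ extends to such a copy. Both are impossible, and hence $t \le s_i$. Using the bounds $1 - u \ge e^{-2u}$ for $0 \le u \le 1/2$ and $s_i \le k$, we now obtain
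$$|N_i(T)| \ge q_i^{(1-\eps)t} \exp\bigg( - \frac{t(t-1)}{32 s_i} - \frac{t(t-1)}{64 s_i} \bigg) n.$$
This contradicts~\eqref{eq:page}, since $3/64 < 1/12$, and the theorem follows.
\end{proof}

It only remains to specialise to the diagonal.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $c$ is small enough, then the condition $2 \le \exp\big( ck/(\log k)^2 \big)$ forces $k$ to be large, so we may assume that $k \ge 2^8$. Let $s = (k-2,\ldots,k-2)$, so that $M(s) = M_r(k)$ and $R_r(k) = N(s) + 1$. By~\eqref{eq:entropy},
$$\log M_r(k) \ge r(k-2) \log r - r \log(rk) \ge \frac{7 rk \log r}{8} \ge \frac{3k \log r}{2} + \frac{rk \log r}{8}.$$
It follows from Theorem~\ref{thm:offdiag} that
$$R_r(k) \le 8k \cdot e^{-\eps rk (\log r)/8} M_r(k) = 8k \cdot \exp\bigg( - \frac{2^{-22} k}{\log k \, \log(rk)} \bigg) M_r(k).$$
Finally, since $\log r \le ck/(\log k)^2$, we have
$$\frac{k}{\log k \, \log(rk)} \ge \frac{1}{2} \min\bigg\{ \frac{\log k}{c}, \, \frac{k}{(\log k)^2} \bigg\} \ge 2^{23} \log(8k)$$
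if $c$ is sufficiently small. The factor of $8k$ can therefore be absorbed by replacing $2^{-22}$ with $2^{-23}$, and this proves the theorem.
\end{proof}

\appendix

\section{Bounding multinomial coefficients}\label{app}

Here we prove the two lemmas that were stated in Section~\ref{sec:final}.

\begin{proof}[Proof of Lemma~\ref{lem:ESz}]
We have $N(0) = M(0) = 1$, and for every non-zero $s \in \cS$ we have
$$N(s) \le 1 + \sum_{i \,:\, s_i > 0} N(s - e_i) \qquad \text{and} \qquad M(s) = \sum_{i \,:\, s_i > 0} M(s - e_i),$$
where the inequality follows by considering the neighbourhoods of a single vertex. By induction on $|s|$, it follows that
$$\frac{N(s)}{M(s)} \le \sum_{j=0}^{|s|} \max\bigg\{ \frac{1}{M(u)} : u \in \cS, \, |u| = j \bigg\}.$$
Each term is at most $1$. If $j > 2(k-2)$, then $u$ has at least three non-zero coordinates, and so $M(u) \ge j(j-1)$. The sum is therefore at most $(2k - 3) + 1$.
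\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:multinomial}]
Set $K = |s|$. The multinomial expansion of $(q_1 + \cdots + q_r)^K = 1$ has at most $(K+1)^r \le (rk)^r$ terms, the largest of which is $M(s) \, q_1^{s_1} \cdots q_r^{s_r}$. This gives~\eqref{eq:entropy}. For~\eqref{eq:ratio}, observe that
$$\frac{M(s - te_i)}{M(s)} = \prod_{j=0}^{t-1} \frac{s_i - j}{K - j} = q_i^t \prod_{j=0}^{t-1} \bigg( 1 - \frac{j(1 - q_i)}{s_i (1 - j/K)} \bigg) \le q_i^t \prod_{j=0}^{t-1} e^{-j/3s_i},$$
since $1 - q_i \ge 1/3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A72} H.~L.~Abbott, A note on Ramsey's theorem, \emph{Canad. Math. Bull.} \textbf{15} (1972), 9--10.

\bibitem{Involve} V.~Balaji, P.~Lamb, A.~Lott, D.~Patel, A.~Rice, S.~Singh and C.~R.~Ward, The pigeonhole principle and multicolor Ramsey numbers, \emph{Involve} \textbf{15} (2022), 857--884.

\bibitem{BBCGHMST} P.~Balister, B.~Bollob\'as, M.~Campos, S.~Griffiths, E.~Hurley, R.~Morris, J.~Sahasrabudhe and M.~Tiba, Upper bounds for multicolour Ramsey numbers, \emph{J. Amer. Math. Soc.} \textbf{39} (2026), 765--780.

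\bibitem{BRS} R.~Beigel, N.~Reingold and D.~Spielman, PP is closed under intersection, \emph{J. Comput. System Sci.} \textbf{50} (1995), 191--202.

\bibitem{CGMS} M.~Campos, S.~Griffiths, R.~Morris and J.~Sahasrabudhe, An exponential improvement for diagonal Ramsey, \emph{Ann. of Math.} \textbf{203} (2026), 869--932.

\bibitem{CP} M.~Campos and C.~Pohoata, An update on multicolor Ramsey lower bounds, arXiv:2601.15183.

\bibitem{Eliahou} S.~Eliahou, An adaptive upper bound on the Ramsey numbers $R(3,\ldots,3)$, arXiv:1912.05353.

\bibitem{E47} P.~Erd\H{o}s, Some remarks on the theory of graphs, \emph{Bull. Amer. Math. Soc.} \textbf{53} (1947), 292--294.

\bibitem{ESz35} P.~Erd\H{o}s and G.~Szekeres, A combinatorial problem in geometry, \emph{Compositio Math.} \textbf{2} (1935), 463--470.

\bibitem{GG} R.~E.~Greenwood and A.~M.~Gleason, Combinatorial relations and chromatic graphs, \emph{Canad. J. Math.} \textbf{7} (1955), 1--7.

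\bibitem{GNNW} P.~Gupta, N.~Ndiaye, S.~Norin and L.~Wei, Optimizing the CGMS upper bound on Ramsey numbers, arXiv:2407.19026.

\bibitem{Jo} S.~Jo, An improved upper bound for multicolour Ramsey numbers, arXiv:2609.04596.

\bibitem{NT} I.~Narang and Y.~Tang, Schrijver number quasi-tensorization and multicolor Ramsey bounds via robust OR polynomials, arXiv:2607.25023.

\bibitem{Newman} D.~J.~Newman, Rational approximation to $|x|$, \emph{Michigan Math. J.} \textbf{11} (1964), 11--14.

\bibitem{OAI} OpenAI, Ten advances in mathematics and theoretical computer science, August 2026, \url{https://cdn.openai.com/pdf/ten-proofs-oai.pdf}.

\bibitem{Schur} I.~Schur, \"Uber die Kongruenz $x^m + y^m \equiv z^m \pmod p$, \emph{Jahresber. Deutsch. Math.-Verein.} \textbf{25} (1916), 114--117.

\bibitem{YM} G.~Yang and Y.~Mao, Multicolour Ramsey numbers and a conjecture of Morris, arXiv:2608.01962.

\end{thebibliography}

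\end{document}
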